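\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\mni}{\medskip\noindent}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcP}{\mathcal{P}}

\title[Strong approximation over global function fields]
{Strong approximation for general complete intersections over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

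\begin{document}

\begin{abstract}
We prove strong approximation for systems of polynomials of degrees $d_1,\dots,d_c$ in at least $10^4\sum d_i^3$ variables whose leading forms are general. This holds over every global function field, with no condition on the characteristic, the constant field or the genus. In particular, general projective complete intersections in this range satisfy weak approximation. The main step is an inhomogeneous version of Lang's $C_2$ theorem, which needs only quadratically many variables.
\end{abstract}

\maketitle

\section{Statement of the Theorem}\label{sec-state}

\mni
Over a global function field, forms of degrees $d_1,\dots,d_c$ in more than $\sum d_i^2$ variables have a nontrivial common zero, \cite{Lang}. Starr and Xu explained this by rational simple connectedness, \cite{SX}. Over the function field of a complex curve, that geometry also yields weak and strong approximation, \cite{Hassett}, \cite{CZ}. Over a finite constant field it has stopped at existence: the point found in a compactified space of sections may lie on the boundary, and then any prescribed local conditions are lost. We prove both approximation theorems for general complete intersections over every global function field, including $\FF_2(t)$, in a number of variables that is cubic in the degrees.

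\mni
The key ingredient is a \emph{lower} bound for the degree of the indicator function of a space of sections over $\FF_p$. The argument of Chevalley and Warning gives an upper bound, and the two bounds are incompatible if all solutions lie at infinity. The lower bound follows from one Zariski open condition on the generic fiber. Fibers of bad reduction, however singular, contribute only a bounded error.

\begin{notat}\label{notat-main}
Fix a prime $p$ and integers $d_1,\dots,d_c\geq 2$. Denote by $\mcG$ the affine space over $\FF_p$ of tuples $G=(G_1,\dots,G_c)$ of polynomials in $n$ variables with $\deg G_i\leq d_i$. Denote by $\mcF\subset\mcG$ the subspace of tuples of forms of degrees $d_1,\dots,d_c$. The \emph{leading part} of $G$ is the point of $\mcF$ formed by the degree $d_i$ parts of the $G_i$. A zero of $G$ is \emph{nonsingular} if the Jacobian matrix has rank $c$ there. For a place $v$ of a global function field $K$, the completion is $K_v$ and its valuation ring is $\OO_v$. Finally, put
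$$
b(d)=\min\{d^2,\,5000\,d\}.
$$
\end{notat}

\begin{thm}\label{thm-main}
Assume that
$$
n\ \geq\ 2\sum_{i=1}^c d_i^2\,b(d_i)\ =\ \sum_{i=1}^c\min\{2d_i^4,\,10^4d_i^3\}.
$$
There is a dense open subscheme $U\subset\mcF$ with the following property. Let $K$ be a global function field of characteristic $p$, let $G\in\mcG(K)$ have leading part in $U(K)$, and let $\infty$ be a place of $K$. For every $v\neq\infty$, let $B_v\subset K_v^n$ be an open set containing a nonsingular zero of $G$, with $B_v=\OO_v^n$ for all but finitely many $v$. Then $G$ has a zero in $K^n$ that lies in every $B_v$.
\end{thm}

\mni
Thus, when the affine variety $G=0$ is smooth, it satisfies the integral Hasse principle and strong approximation off any one place. The terms of $G$ of lower degree are arbitrary.

\begin{cor}\label{cor-WA}
For $n$, $U$ and $K$ as in Theorem \ref{thm-main}, let $X\subset\PP^{n-1}_K$ be a smooth complete intersection defined by a point of $U(K)$. Then $X(K)$ is nonempty and dense in $\prod_v X(K_v)$. In particular, it is Zariski dense in $X$.
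\end{cor}

\mni
Without local conditions, quadratically many variables suffice.

\begin{thm}\label{thm-affine}
Assume that $n\geq\sum d_i\,b(d_i)$, for instance that $n\geq 5000\sum d_i^2$. There is a dense open subscheme $U'\subset\mcF$ such that, for every global function field $K$ of characteristic $p$, every $G\in\mcG(K)$ with leading part in $U'(K)$ has a zero in $K^n$. No such open subscheme exists if $n<\sum d_i^2$.
\end{thm}

\mni
All three results are proved in Subsection \ref{subsec-proofs}.

\begin{rmk}\label{rmk-hist}
The closest earlier results are the following.
\begin{enumerate}
\item[(1)] \emph{Complex curves.} Hassett deduced weak approximation from rational simple connectedness, \cite[Section 4]{Hassett}, a property proved for low degree complete intersections by de Jong and Starr, \cite{dJS}. Chen and Zhu proved strong approximation when $n\geq\sum d_i^2$, \cite{CZ}. The idea of Section \ref{sec-curves}, to join well chosen points by a rational curve and then approximate on that curve, comes from \cite{Hassett} and \cite{CZ}. What is needed over a global field is a way to produce the curve.
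\item[(2)] \emph{The circle method.} Adapting \cite{Birch}, Lee proved an asymptotic formula and weak approximation over $\FF_q(t)$ for $p>d$, \cite{Lee}. For a smooth hypersurface his condition is $n>(d-1)2^d$. Hase-Liu obtained the asymptotic formula over $\FF_q(t)$ for $n>2d(d-1)$, provided that $p>d$ and that $q$ is large, at least $q>(d-1)^2$, \cite{HL}. Where these theorems apply they give more than ours, since they count points on every smooth hypersurface. For a fixed field, however, they concern only the finitely many degrees $d<p$. The quadratic weights in Proposition \ref{prop-Q} resemble those that Hase-Liu uses to degenerate Jacobian ideals.
\item[(3)] \emph{Special equations.} Tian proved the Hasse principle for quadrics, cubics and intersections of two quadrics, under restrictions on the dimension and the characteristic, \cite{Tian}. Sums of $d$th powers can be treated in small characteristic with few variables, \cite{LW}.
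\end{enumerate}
To our knowledge, Theorem \ref{thm-main} is the first approximation theorem over a fixed global field that covers a dense open set of hypersurfaces of every degree with a polynomial number of variables.
\end{rmk}

\begin{rmk}\label{rmk-limits}
Weak approximation is expected for all smooth complete intersections in Lang's range and beyond, cf. \cite[Section 1]{Tian}. We do not prove that. Our range is cubic, and the generality hypothesis is really used. For example, Hypothesis \ref{hyp-full} below fails for Fermat forms of degree $\geq p$.
\end{rmk}

\section{Annihilators and Rational Points}\label{sec-ann}

\mni
Let $k$ be a field of characteristic $p$. For variables $y=(y_1,\dots,y_N)$, denote by $A$ the graded ring $k[y]/(y_1^p,\dots,y_N^p)$. In this section the $d_i$ are arbitrary positive integers.

\begin{defn}\label{defn-full}
A \emph{system} is a finite list $E=(E_1,\dots,E_R)$ of forms in $k[y]$, possibly zero, with assigned degrees $d_i\geq 1$. Denote by $\alpha(E)$ the least degree of a nonzero homogeneous $g\in A$ with $gE_i=0$ for all $i$. The system is \emph{full} if
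$$
\alpha(E)\ \geq\ (p-1)\sum_i d_i.
$$
\end{defn}

\mni
Such an element $g$ exists, for instance the monomial of top degree. By duality, $N(p-1)-\alpha(E)$ is the top degree of $A/(E)$. That number has been studied in connection with socles of Frobenius powers and diagonal $F$-thresholds, \cite{KV}, \cite{Li}.

\begin{lem}\label{lem-alpha}
The invariant $\alpha$ has the following properties.
\begin{enumerate}
\item[(i)] It is unchanged by field extension and by linear change of variables. In a family of systems, the condition $\alpha\geq\lambda$ is open.
\item[(ii)] For systems $E$ and $E'$ in disjoint sets of variables, $\alpha(E\sqcup E')=\alpha(E)+\alpha(E')$. In particular, unused variables do not affect $\alpha$.
\item[(iii)] Give the variables integer weights. Suppose that every monomial of $E_i$ has weight $\geq w_i$, and let $E_i'$ be the part of weight $w_i$. Then $\alpha(E)\geq\alpha(E')$.
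\item[(iv)] Also $\alpha(E)\geq\alpha(E')$ if $E'$ is the restriction of $E$ to a linear subspace, or if every member of $E'$ is a linear combination of members of $E$.
\end{enumerate}
\end{lem}

\begin{proof}
The ideal defining $A$ is generated by the $p$th powers of all linear forms. The condition $\alpha\geq\lambda$ says that the linear maps $A_j\to\bigoplus_iA_{j+d_i}$ are injective for $j<\lambda$. This proves (i). For (ii), the annihilator of $E\sqcup E'$ is the tensor product of the two annihilators. For (iii), if $g$ is annihilated by $E$, then its part of least weight is annihilated by $E'$. Restriction to a coordinate subspace is the case of (iii) where $w_i=0$, the discarded variables have weight $1$, and the others have weight $0$. The last assertion is clear.
\end{proof}

\mni
Every function $\FF_p^N\to\FF_p$ is represented by a unique \emph{reduced} polynomial, that is, one of degree $<p$ in each variable.

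\begin{lem}\label{lem-ind}
Let $\Phi$ be a system over $\FF_p$ of degrees $d_1,\dots,d_R$. Let $P$ be the reduced polynomial of the indicator function of its zero set in $\FF_p^N$. Then $P\neq0$, and
$$
\alpha(\Phi)\ \leq\ \deg P\ \leq\ (p-1)\sum_i d_i.
$$
\end{lem}

\begin{proof}
The origin is a zero, so $P\neq 0$. The upper bound holds because $P$ is the reduction of $\prod_i(1-\Phi_i^{p-1})$ modulo the relations $y_j^p=y_j$. Let $g\in A$ be the top degree part of $P$. The function $P\Phi_i$ vanishes identically, so its reduction is zero. The part of degree $\deg P+d_i$ of that reduction is $g\Phi_i\in A$. Thus $g\Phi_i=0$ for all $i$.
\end{proof}

\begin{defn}\label{defn-curves}
For $\mu\geq0$, denote by $E[\mu]$ the system of all coefficients in $t$ of the polynomials
$$
E_i\bigl(y^{(0)}+y^{(1)}t+\dots+y^{(\mu)}t^\mu\bigr),
$$
where the $y^{(a)}$ are vectors of new variables. It has $d_i\mu+1$ members of degree $d_i$ for each $i$.
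\end{defn}

\mni
These are the equations of the space of polynomial curves of degree $\leq\mu$ in the cone $E=0$. The next hypothesis plays the role that rational simple connectedness plays in \cite{SX}.

\begin{hyp}\label{hyp-full}
Let $K$ be a global function field of characteristic $p$. Let $G_1,\dots,G_R\in K[y_1,\dots,y_N]$ have $\deg G_i\leq d_i$, and let $E_i$ be the degree $d_i$ part of $G_i$. Put $\Delta=\sum d_i^2$. Assume that $E[\mu]$ is full for some $\mu\geq\Delta$.
\end{hyp}

\begin{thm}\label{thm-crit}
Under Hypothesis \ref{hyp-full}, the polynomials $G_1,\dots,G_R$ have a common zero in $K^N$.
\end{thm}

\begin{proof}
Put $m=\mu+1$. Since $m>\Delta$,
\begin{equation}\label{eq-num}
\sum_i d_i(d_i\mu+1)\ =\ m\Delta-\sum_i d_i(d_i-1)\ \geq\ m(\Delta-1)+1.
\end{equation}
Let $C$ be the smooth, projective, connected $\FF_p$-curve with function field $K$. It need not be geometrically connected. Degrees and dimensions are taken over $\FF_p$. Fix an effective divisor $H$ such that $H^1(C,\OO(H))=0$ and all coefficients of the $G_i$ lie in $H^0(C,\OO(H))$. By Lemma \ref{lem-alpha}(i), there is a dense open $C^o\subset C\setminus H$ such that the specialization of $E[\mu]$ at every geometric point of $C^o$ is full. Let $D\in C^o$ be a closed point, of degree $e$. This degree can be taken arbitrarily large. Put
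$$
\Lambda=H^0\bigl(C,\OO(mD+H)\bigr),\qquad W_i=H^0\bigl(C,\OO(d_imD+(d_i+1)H)\bigr).
$$
By Riemann--Roch, $\dim\Lambda=me+O(1)$ and $\dim W_i=d_ime+O(1)$. Here and below, $O(1)$ is bounded independently of $D$.

\mni
The homogenization $z^{d_i}G_i(y/z)$ defines a polynomial map $\Lambda\times\Lambda^N\to W_i$. In bases, these maps form a system $\widetilde\Phi$ over $\FF_p$, with $\dim W_i$ members of degree $d_i$ for each $i$. Let $\Phi$ be its restriction to $z=0$. This is the system of coordinates of the maps $E_i:\Lambda^N\to W_i$.

\mni
Suppose that the $G_i$ have no common zero in $K^N$. Then $z=0$ at every $\FF_p$-zero of $\widetilde\Phi$. So the reduced polynomial of the indicator function for $\widetilde\Phi$ is
$$
P(y)\prod_{j=1}^{\dim\Lambda}(1-z_j^{p-1}),
$$
where $P$ is the one for $\Phi$, and the $z_j$ are the coordinates on $\Lambda$. Apply the upper bound of Lemma \ref{lem-ind} to $\widetilde\Phi$, and the lower bound to $\Phi$. This gives
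\begin{equation}\label{eq-upper}
\alpha(\Phi)\ \leq\ (p-1)\Bigl(\sum_i d_i\dim W_i-\dim\Lambda\Bigr)\ =\ (p-1)\,e\,m(\Delta-1)+O(1).
\end{equation}

\mni
Next we bound $\alpha(\Phi)$ from below, working over $k=\overline{\FF}_p$. Let $u_1,\dots,u_e\in C_k$ be the points over $D$, with local parameters $t_1,\dots,t_e$. Because $H^1(C_k,\OO(H))=0$, for $1\leq j\leq e$ and $1\leq a\leq m$ there exists $\sigma_{j,a}\in\Lambda\otimes k$ that has polar part $t_j^{-a}$ at $u_j$ and is regular at the other points over $D$. These sections are linearly independent. Restrict $\Phi$ to the subspace of vectors
$$
y=\sum_{j,a}y_{j,a}\,\sigma_{j,a},\qquad y_{j,a}\in k^N,
$$
and give the coordinates of $y_{j,a}$ weight $a$.

\mni
For $d_i\leq\beta\leq d_im$, consider the coefficient of $t_j^{-\beta}$ in the Laurent expansion of $E_i(y)$ at $u_j$. It is a $k$-linear combination of members of $\Phi$. The coefficients of $E_i$ are regular at $u_j$. The section $\sigma_{j',a}$ has a pole of order $a$ at $u_j$ if $j'=j$, and is regular there otherwise. Hence every monomial in this Laurent coefficient has weight $\geq\beta$. Its part of weight $\beta$ is the coefficient of $t^{-\beta}$ in
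$$
E_{i,u_j}\bigl(y_{j,1}t^{-1}+\dots+y_{j,m}t^{-m}\bigr),
$$
where $E_{i,u_j}$ is the specialization of $E_i$ at $u_j$. For fixed $j$, these parts form the specialization of $E[\mu]$ at $u_j$, which is full. For distinct $j$ they involve disjoint variables. By Lemma \ref{lem-alpha} and \eqref{eq-num},
$$
\alpha(\Phi)\ \geq\ (p-1)\,e\,\bigl(m(\Delta-1)+1\bigr).
$$
For large $e$, this contradicts \eqref{eq-upper}.
\end{proof}

\section{Full Forms}\label{sec-full}

\mni
Fullness is an open condition, so one example proves it for the general member of an irreducible family. In this section we construct the examples. They need not be smooth.

\subsection{Strings}\label{subsec-strings}

Let $f$ be a form of degree $d\geq1$. Since $f^p=0$ in $A$, multiplication by $f$ makes $A$ a graded module over $k[u]/(u^p)$, where $\deg u=d$. Such a module is a direct sum of cyclic graded modules, which we call \emph{strings}. A string of length $\ell\leq p$ occupies degrees $j,j+d,\dots,j+(\ell-1)d$, and its \emph{center} is $j+(\ell-1)d/2$. Strings of length $p$ are free.

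\begin{notat}\label{notat-center}
Denote by $\zeta(f)$ the least center of a string of length $<p$ in $A$. If there is none, put $\zeta(f)=+\infty$.
\end{notat}

\mni
The first part of the next lemma is a standard fact on tensor products of Jordan blocks, cf. \cite{HM}. We include a proof.

\begin{lem}\label{lem-center}
Let $f$ and $f'$ be forms of degree $d$ in disjoint sets of variables.
\begin{enumerate}
\item[(i)] We have $\zeta(f+f')\geq\zeta(f)+\zeta(f')$.
\item[(ii)] If multiplication by $f$ is injective on $A_j$ for all $j<\lambda$, then $\zeta(f)\geq\lambda/2$.
\item[(iii)] If $\zeta(f)\geq(p-1)d$, then $f$ is full.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u$ act on tensor products by $u\otimes1+1\otimes u$. Allowing half-integer degrees, denote by $J_\ell$ the string of length $\ell$ and center $0$. The module $J_p\otimes J_\ell$ is free, because
$$
k[u_1,u_2]/(u_1^p,u_2^\ell)=k[u_1,u_2]/\bigl((u_1+u_2)^p,u_2^\ell\bigr).
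$$
For $1\leq\ell<p$, the module $J_2\otimes J_\ell$ needs at most two generators, and $u^\ell(1\otimes1)=\ell\,(u\otimes u^{\ell-1})\neq0$. Comparing graded dimensions gives $J_2\otimes J_\ell\cong J_{\ell+1}\oplus J_{\ell-1}$, where $J_0=0$. By induction, $J_\ell$ is a summand of $J_2^{\otimes(\ell-1)}$, and every nonfree string in a tensor power of $J_2$ has center $0$. By the Krull--Schmidt theorem, every nonfree string in $J_\ell\otimes J_{\ell'}$ has center $0$. Shifting degrees proves (i).

\mni
The kernel of multiplication by $f$ is spanned by the top elements of the strings, and all strings lie in degrees $\geq0$. This proves (ii). The top of a free string has degree $\geq(p-1)d$, and the top of any other string has degree $\geq\zeta(f)$. This proves (iii).
\end{proof}

\subsection{Sums of Monomials}\label{subsec-mon}

\begin{lem}\label{lem-block}
Let $\delta_1,\delta_2,\delta_3\geq0$ be integers with sum $d\geq1$. There is a full form over $\FF_p$ in at most $b(d)$ variables, divided into three groups, that is homogeneous of degree $\delta_i$ in the $i$th group.
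\end{lem}

\begin{proof}
If $d=1$, take a single variable. Assume that $d\geq2$. By Lemma \ref{lem-center}, if $f$ has the required multidegree, then a sum of $r$ copies of $f$ in disjoint variables is full as soon as $r\zeta(f)\geq(p-1)d$.

\mni
First take $f=y_1\cdots y_d$. Its strings are generated by the monomials $y^a$ with $\min a_i=0$. With $a_+=\max a_i$, such a string has length $p-a_+$ and center at least
$$
a_++d(p-1-a_+)/2\ \geq\ p-1.
$$
So $d$ copies suffice, which gives the bound $d^2$.

\mni
For the linear bound, put $\eta=\lfloor p/2\rfloor$ and $\rho=d/\eta$. Write each $\delta_i$ as a sum of $\lceil\delta_i/\eta\rceil$ positive integers $\leq\eta$. This gives $h<\rho+3$ exponents in all, each attached to one of the three groups. A \emph{placement} assigns distinct variables to these exponents, each from the appropriate group. It determines a monomial of multidegree $(\delta_1,\delta_2,\delta_3)$.

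\mni
If $\rho<24$, let $f$ be one such monomial, in at most $27$ variables. Multiplication by $f$ is injective in degrees $<p-\eta$, so $\zeta(f)\geq p/4$. Thus $4d$ copies suffice, with at most $108d$ variables.

\mni
Now assume that $\rho\geq24$, so that $h\leq9\rho/8$. Put $\lceil48\rho\rceil$ variables in each group, hence at most $145\rho$ in all. Let $\mathcal S$ be the collection of all sets of $j=\lfloor\rho/8\rfloor$ variables. Since $(3\cdot145\rho/x)^x$ increases with $x$ for $0<x\leq\rho/8$,
$$
\#\mathcal S\ \leq\ (3\cdot145\rho/j)^j\ \leq\ 3480^{\rho/8}.
$$
We claim that there are placements, one for each $S\in\mathcal S$, such that the placement for $S$ uses no variable in $S$, and any two of them share at most $\rho/2$ variables.

\mni
Choose them one at a time. For the set $S$, assign the $h$ exponents in turn, each to a uniformly random unused variable of the appropriate group outside $S$. At every step there are at least $48\rho-j-h\geq45\rho$ choices. So each step hits a given earlier placement with conditional probability at most $h/(45\rho)\leq1/40$. The probability of hitting it more than $\rho/2$ times is therefore at most
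$$
2^h\,40^{-\rho/2}\ \leq\ (2^9/40^4)^{\rho/8}\ =\ 5000^{-\rho/8}.
$$
There are fewer than $5000^{\rho/8}$ earlier placements, so a suitable choice exists. This proves the claim.

\mni
Let $f_S$ be the monomial of the placement for $S$, and put $f=\sum_Sf_S$. For $S\neq S'$, the greatest common divisor of $f_S$ and $f_{S'}$ has degree at most $\eta\rho/2=d/2$. Let $g\in A$ be nonzero and homogeneous of degree $<d/8$, and let $y^a$ be a monomial of $g$. Since $p-\eta\geq\eta$, fewer than $\rho/8$ variables occur in $y^a$ with exponent $\geq p-\eta$. Choose $S\in\mathcal S$ containing all of them. Then $y^af_S\neq0$ in $A$. An equality $y^af_S=y^{a'}f_{S'}$ with $S'\neq S$ would make $y^a$ divisible by $f_{S'}/\gcd(f_S,f_{S'})$, which has degree $\geq d/2$. That is impossible, so $y^af_S$ occurs in $gf$ with nonzero coefficient.

\mni
Thus multiplication by $f$ is injective in degrees $<d/8$, and $\zeta(f)\geq d/16$. So $16(p-1)$ copies suffice. Since $p-1\leq2\eta$, they use at most $32\eta\cdot145\rho=4640d$ variables.
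\end{proof}

\subsection{Curves and Surfaces}\label{subsec-Q}

\begin{prop}\label{prop-Q}
For every $d\geq1$ and for $r=1,2$, there is a form $Q_d^{(r)}$ of degree $d$ over $\FF_p$, in at most $d^rb(d)$ variables, such that $Q_d^{(1)}[\mu_1]$ and $Q_d^{(2)}[\mu_1][\mu_2]$ are full for all $\mu_1,\mu_2\geq0$.
\end{prop}

\begin{proof}
For $\kappa\in\{0,\dots,d-1\}^r$, define $\epsilon^1,\dots,\epsilon^d\in\{0,1\}^r$ by the rule that $\epsilon^l_i=1$ if and only if $l\leq\kappa_i$. These vectors have sum $\kappa$ and take at most three distinct values. By Lemma \ref{lem-block}, there is a full form $f_\kappa$ of degree $d$, in at most $b(d)$ variables, with the following labeling. Each variable carries one of these values as its label, and the labels of the $d$ factors of each monomial sum to $\kappa$. Put
$$
Q=Q^{(r)}_d=\sum_\kappa f_\kappa,
$$
with disjoint variables for distinct $\kappa$.

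\mni
Write $t=(t_1,\dots,t_r)$ and $\mu=(\mu_1,\dots,\mu_r)$, and compare vectors coordinatewise. The system in question consists of the coefficients of $t^\beta$ in $Q(y(t))$ for $0\leq\beta\leq d\mu$, where $y(t)$ has multidegree $\leq\mu$. Put
$$
I_\kappa=\{a\in\ZZ_{\geq0}^r:\ da+\kappa\leq d\mu\}.
$$
Each $\beta$ in our range equals $da+\kappa$ for a unique $\kappa$ and a unique $a\in I_\kappa$. Restrict to the subspace where each variable $y$ of $f_\kappa$, with label $\epsilon$, is replaced by
$$
y(t)=\sum_{a\in I_\kappa}y_a\,t^{a+\epsilon}.
$$
This has multidegree $\leq\mu$, since $\epsilon_i=1$ forces $\kappa_i>0$ and hence $a_i<\mu_i$. Give $y_a$ the weight $\|da+\kappa\|^2$, for the Euclidean norm.

\mni
Consider a monomial arising from $f_\kappa$ whose factors have indices $a^1,\dots,a^d$. It occurs in the coefficient of $t^\beta$ for
$$
\beta=\kappa+\sum_la^l=\frac1d\sum_l(da^l+\kappa).
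$$
By strict convexity its weight is at least $d\|\beta\|^2$, with equality exactly when $da^l+\kappa=\beta$ for all $l$. Thus, for $\beta=da+\kappa$, the part of weight $d\|\beta\|^2$ in the coefficient of $t^\beta$ is the form $f_\kappa$ in the variables $y_a$. These forms are full, and they involve disjoint variables for distinct $\beta$. Now apply Lemma \ref{lem-alpha}.
\end{proof}

\section{Interpolating Curves}\label{sec-curves}

\mni
We return to Notation \ref{notat-main}. A polynomial curve in $G=0$ through a given finite set of points is a solution of an inhomogeneous system. We show that Theorem \ref{thm-crit} applies to this system when the points form two general linear sections. One section will contain a rational point, and the other will carry the local conditions.

\subsection{Frames}\label{subsec-frames}

\begin{defn}\label{defn-frame}
A \emph{frame} is a point $a=(a_0,\dots,a_c)$ of $\mcA=(\Aff^n)^{c+1}$. For $\xi\in\Aff^c$, put $a(\xi)=a_0+\xi_1a_1+\dots+\xi_ca_c$. For $G\in\mcG$ with leading part $F$, denote by $Z(G,a)\subset\Aff^c$ the scheme $G(a(\xi))=0$. A triple $(G,a,a')$ is \emph{admissible} if the following hold.
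\begin{enumerate}
\item[(i)] Neither $F(\sum_{j\geq1}\xi_ja_j)=0$ nor $F(\sum_{j\geq1}\xi_ja'_j)=0$ has a nonzero geometric solution $\xi$.
\item[(ii)] The scheme $Z=Z(G,a)\sqcup Z(G,a')$ is \'etale, and $\xi_1:Z\to\Aff^1$ is a closed immersion.
\end{enumerate}
\end{defn}

\mni
Condition (i) is open. Where it holds, each of the two schemes is a complete intersection in $\PP^c$ missing the hyperplane at infinity. So $Z$ is finite and flat over the parameter space, of degree $M=2d_1\cdots d_c$, and (ii) is open as well. Denote by $\mcP\subset\mcG\times\mcA\times\mcA$ the open subscheme of admissible triples.

\mni
Over $\mcP$, the function $s=\xi_1$ identifies $Z$ with the zero scheme of a monic, separable polynomial $\varphi(s)$ of degree $M$. The map $Z\to\Aff^n$ given by $a(\xi)$ and $a'(\xi)$ is represented by a unique vector $\gamma(s)$ of polynomials of degree $<M$. By construction, $\varphi$ divides every $G_i(\gamma)$.

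\begin{notat}\label{notat-E}
Write $G_i(\gamma(s)+y)=\sum_{j=0}^{d_i}T_{i,j}(s;y)$, where $T_{i,j}$ is homogeneous of degree $j$ in $y$. Thus $T_{i,d_i}=F_i(y)$. Let $y(s)$ be a vector of $n$ polynomials of degree $<M$ with indeterminate coefficients. Denote by $E(G,a,a')$ the following system in these $nM$ indeterminates. For each $i$ it consists of
\begin{enumerate}
\item[(1)] the $M$ coefficients of $T_{i,j}(s;y(s))$ modulo $\varphi$, for each $j$ with $1\leq j<d_i$, and
\item[(2)] the $d_i(M-1)+1$ coefficients of $F_i(y(s))$.
\end{enumerate}
Let $\mu$ be the sum of the squares of the degrees of its members. This integer depends only on $d_1,\dots,d_c$.
\end{notat}

\begin{defn}\label{defn-good}
An admissible triple is \emph{good} if $E(G,a,a')[\mu]$ is full.
\end{defn}

\mni
By Lemma \ref{lem-alpha}(i), the good triples form an open subscheme of $\mcP$.

\begin{lem}\label{lem-curve}
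For every good triple $(G,a,a')$ over a global function field $K$ of characteristic $p$, there exists $x(s)\in K[s]^n$ with $G(x(s))=0$ and $x\equiv\gamma\pmod\varphi$.
\end{lem}

\begin{proof}
We seek $x=\gamma+\varphi\,y(s)$. Since $\varphi$ divides $T_{i,0}=G_i(\gamma)$, there is a unique expansion
$$
G_i\bigl(\gamma+\varphi\,y(s)\bigr)\ =\ \sum_{j=0}^{d_i}\varphi^j\,T_{i,j}(s;y(s))\ =\ \sum_{j=1}^{d_i}\varphi^j\,\Gamma_{i,j}(s)
$$
with $\deg_s\Gamma_{i,j}<M$ for $j<d_i$. The left side has degree at most $d_i(2M-1)$ in $s$, so $\deg_s\Gamma_{i,d_i}\leq d_i(M-1)$. The term $\varphi^jT_{i,j}$ contributes to $\Gamma_{i,j'}$ only for $j'\geq j$. Hence the coefficients of $\Gamma_{i,j}$ have degree $\leq j$ in the indeterminates, and their parts of degree $j$ are the forms listed in Notation \ref{notat-E}. Thus the coefficients of all the $\Gamma_{i,j}$ satisfy Hypothesis \ref{hyp-full}. By Theorem \ref{thm-crit}, they have a common zero over $K$.
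\end{proof}

\subsection{Existence of Good Frames}\label{subsec-good}

\begin{prop}\label{prop-good}
Assume that $n\geq2\sum d_i^2b(d_i)$. There is a dense open subscheme $U\subset\mcF$ with the following property. For every infinite field $k$ of characteristic $p$ and every $G\in\mcG(k)$ with leading part in $U(k)$, the pairs $(a,a')$ with $(G,a,a')$ good form a dense open subscheme of $(\mcA\times\mcA)_k$.
\end{prop}

\begin{proof}
We first exhibit a good triple $(F,a,a')$ over $\overline\FF_p$ with $F\in\mcF$. With the forms of Proposition \ref{prop-Q}, put $Q_{i,j}=Q_j^{(1)}$ for $1\leq j<d_i$, and put $Q_{i,d_i}=Q^{(2)}_{d_i}$. Write these forms in pairwise disjoint sets of variables $y_{i,j}$, and take further variables $w_0,\dots,w_c$. The total number of variables is at most
$$
c+1+\sum_i\Bigl(d_i^2b(d_i)+\sum_{j<d_i}j\,b(j)\Bigr)\ \leq\ c+1+\frac32\sum_id_i^2b(d_i)\ \leq\ n.
$$
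Any remaining variables are left unused.

\mni
Choose forms $h_i(w)$ of degree $d_i$ whose common zero scheme in $\PP^c$ is finite and reduced, misses $w_0=0$, and is embedded in $\Aff^1$ by $w_1/w_0$. For instance, start with $\prod_{l=1}^{d_i}(w_i-\lambda_lw_0)$ for distinct $\lambda_l$, and make a general linear change of $w_1,\dots,w_c$. Put
$$
F_i=h_i(w)+\sum_{j=1}^{d_i}w_0^{d_i-j}\,Q_{i,j}(y_{i,j}).
$$
Let $a_0,\dots,a_c$ be the unit vectors for the coordinates $w_0,\dots,w_c$, and let $a'=(a_0+\tau a_1,a_1,\dots,a_c)$. Then $Z(F,a')$ is the translate of $Z(F,a)$ by $-\tau$ in the coordinate $\xi_1$. So the triple is admissible for general $\tau$. The $w_0$-coordinate of $\gamma$ is $1$, and its $y_{i,j}$-coordinates vanish.

\mni
Restrict $E(F,a,a')$ to the subspace where the $w$-coordinates of $y(s)$ vanish. There $T_{i,j}$ becomes $Q_{i,j}(y_{i,j})$ for every $j\geq1$. Let $\theta_1,\dots,\theta_M$ be the roots of $\varphi$. For $j<d_i$, the coefficients of $Q_{i,j}(y_{i,j}(s))$ modulo $\varphi$ are related by an invertible matrix to the $M$ forms $Q_{i,j}(y_{i,j}(\theta_l))$. The vectors $y_{i,j}(\theta_l)$ serve as coordinates in place of the coefficients of $y_{i,j}(s)$. After these linear changes, the restricted system is a union, in disjoint variables, of copies of the forms $Q_j^{(1)}$ and of the systems $Q_{d_i}^{(2)}[M-1]$. Restriction and linear changes are compatible with the operation $[\mu]$. So $E(F,a,a')[\mu]$ is full by Proposition \ref{prop-Q} and Lemma \ref{lem-alpha}.

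\mni
Let $U$ be the image in $\mcF$ of the good locus of $\mcF\times\mcA\times\mcA$. It is open because the projection is open, and we have just seen that it is nonempty.

\mni
Now let $G\in\mcG(k)$ have leading part $F\in U(k)$. Since $k$ is infinite, there are frames $a,a'$ over $k$ with $(F,a,a')$ good. The tuple $G^\tau$ with entries $\tau^{d_i}G_i(x/\tau)$ depends polynomially on $\tau$, and it equals $F$ at $\tau=0$. So $(G^\tau,a,a')$ is good for some $\tau\in k^*$. The triple $(G,a/\tau,a'/\tau)$ has the same $Z$ and $\varphi$, and its forms $T_{i,j}$ differ by the nonzero factors $\tau^{j-d_i}$. Hence it is good. The open set of good pairs for $G$ is therefore nonempty, and so it is dense.
\end{proof}

\subsection{Proofs of the Theorems}\label{subsec-proofs}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take $U$ as in Proposition \ref{prop-good}. Let $\Omega\subset(\mcA\times\mcA)_K$ be the dense open subscheme of good pairs for $G$.

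\mni
First we find a good pair whose first frame meets $G=0$ in a $K$-point. Choose $(a,a')\in\Omega(K)$, and let $x(s)$ be a curve as in Lemma \ref{lem-curve}. The scheme $Z(G,a)$ is finite, \'etale and nonempty. By Chebotarev's theorem it has a $K_v$-point $\xi$ for some place $v$, and then $x(\xi_1)=a(\xi)$. For $\xi^*\in K^c$, put
$$
x^*=x(\xi_1^*),\qquad a^*=\Bigl(x^*-\sum_{j\geq1}\xi^*_ja_j,\ a_1,\dots,a_c\Bigr).
$$
Then $a^*(\xi^*)=x^*$ is a zero of $G$, so $\xi^*$ is a $K$-point of $Z(G,a^*)$. As $\xi^*$ tends to $\xi$ in the $v$-adic topology, $a^*$ tends to $a$. Thus we can fix $\xi^*$ so that $(a^*,a')\in\Omega(K)$. Since $Z(G,a^*)$ is \'etale, $x^*$ is a nonsingular zero of $G$.

\mni
Let $S$ be the finite set of places $v\neq\infty$ with $x^*\notin B_v$. For $v\in S$, choose a nonsingular zero $x_v\in B_v$ of $G$. Choose a frame $a_v$ over $K_v$ with $a_v(0)=x_v$, such that $\xi\mapsto G(a_v(\xi))$ has invertible Jacobian at $\xi=0$. By the implicit function theorem, for every frame $a''$ sufficiently close to $a_v$, there is a $K_v$-point $\xi$ of $Z(G,a'')$ with $a''(\xi)\in B_v$. The frames $a''$ with $(a^*,a'')\in\Omega$ form a dense Zariski open subset of $\mcA_K$. By weak approximation for affine space, there is such a frame over $K$ that is sufficiently close to $a_v$ for every $v\in S$.

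\mni
Apply Lemma \ref{lem-curve} to $(G,a^*,a'')$, obtaining a curve $x''(s)\in K[s]^n$. It passes through $x^*$ at $s=\xi_1^*$. For each $v\in S$, it passes through a point of $B_v$ at a parameter in $K_v$. So for every $v\neq\infty$ the open set
$$
\{s\in K_v:\ x''(s)\in B_v\}
$$
is nonempty. For almost all $v$ it contains $\OO_v$, because $x''(s)$ has $v$-integral coefficients. By strong approximation for the affine line, \cite[Theorem 6.13]{Rosen}, some $s\in K$ lies in all of these sets. Then $x''(s)$ is the required zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-WA}]
Let $F\in U(K)$ define $X$. The previous proof gives a nonsingular zero $x^*\in K^n$ of $F$. It is nonzero because $d_i\geq2$, so $X(K)$ is nonempty. Suitable multiples of $x^*$ are nonsingular zeros in every $\OO_v^n$.

\mni
Let $S$ be a finite set of places, with a point of $X(K_v)$ given for each $v\in S$. Lift these points to $K_v^n\setminus\{0\}$, where they are nonsingular zeros of $F$. Apply Theorem \ref{thm-main} with $\infty\notin S$, with small neighborhoods of the lifts for $v\in S$, and with $B_v=\OO_v^n$ otherwise. This proves weak approximation. Zariski density follows, since $X$ is smooth and irreducible and $X(K_v)$ is nonempty.
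\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-affine}]
Let $U'\subset\mcF$ be the open subscheme where $F[\Delta]$ is full, with $\Delta=\sum d_i^2$. By Proposition \ref{prop-Q} and Lemma \ref{lem-alpha}(ii), it contains the tuple $(Q^{(1)}_{d_1},\dots,Q^{(1)}_{d_c})$, written in disjoint variables. So it is dense, and Theorem \ref{thm-crit} gives the first assertion.

\mni
For the second assertion, fix $K$ and a place $v$ with uniformizer $\pi$. If $\nu$ is the norm form of the unramified extension of $K_v$ of degree $d$, then $\sum_{j=0}^{d-1}\pi^j\nu(x_j)$ is an anisotropic form of degree $d$ in $d^2$ variables. So if $n+1\leq\sum d_i^2$, there are forms of degrees $d_1,\dots,d_c$ in $n+1$ variables with no nontrivial common zero over $K_v$. By compactness of $\PP^n(K_v)$, the same is true of all nearby tuples. Dehomogenizing gives a nonempty open subset of $\mcG(K_v)$ whose members have no zero in $K_v^n$. For every dense open subscheme of $\mcF$, this subset contains a point of $\mcG(K)$ with leading part in that subscheme.
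\end{proof}

\begin{thebibliography}{Has10}

\bibitem[Bir62]{Birch}
B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. Ser. A \textbf{265} (1962), 245--263.

\bibitem[CZ15]{CZ}
Q. Chen and Y. Zhu, \emph{Strong approximation over function fields}, arXiv:1510.04647.

\bibitem[dJS06]{dJS}
A. J. de Jong and J. M. Starr, \emph{Low degree complete intersections are rationally simply connected}, preprint, 2006.

\bibitem[HM93]{HM}
C. Han and P. Monsky, \emph{Some surprising Hilbert--Kunz functions}, Math. Z. \textbf{214} (1993), 119--135.

\bibitem[HL26]{HL}
M. Hase-Liu, \emph{Birch's theorem over function fields with quadratically many variables}, arXiv:2608.27285.

\bibitem[Has10]{Hassett}
B. Hassett, \emph{Weak approximation and rationally connected varieties over function fields of curves}, arXiv:1008.2711.

\bibitem[KV06]{KV}
A. R. Kustin and A. N. Vraciu, \emph{Socle degrees of Frobenius powers}, arXiv:math/0606511.

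\bibitem[Lan52]{Lang}
S. Lang, \emph{On quasi algebraic closure}, Ann. of Math. (2) \textbf{55} (1952), 373--390.

\bibitem[Lee11]{Lee}
S. A. Lee, \emph{Birch's theorem in function fields}, arXiv:1109.4953.

\bibitem[Li12]{Li}
J. Li, \emph{Asymptotic behavior of the socle of Frobenius powers}, arXiv:1204.2338.

\bibitem[LW10]{LW}
Y.-R. Liu and T. D. Wooley, \emph{Waring's problem in function fields}, J. Reine Angew. Math. \textbf{638} (2010), 1--67.

\bibitem[Ros02]{Rosen}
M. Rosen, \emph{Number theory in function fields}, Graduate Texts in Mathematics 210, Springer, 2002.

\bibitem[SX17]{SX}
J. M. Starr and C. Xu, \emph{Rational points of rationally simply connected varieties over global function fields}, arXiv preprint, March 2017.

\bibitem[Tia15]{Tian}
Z. Tian, \emph{Hasse principle for three classes of varieties over global function fields}, arXiv:1505.06548.

\end{thebibliography}

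\end{document}
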